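\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\sv}{\mathfrak s}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title{Homogenization of the Stokes and Navier-Stokes systems with freely moving rigid inclusions at non-vanishing volume fraction}
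\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous incompressible fluid on the $n$-dimensional torus, $n=2,3$, which carries about $\e^{-n}$ freely moving rigid bodies of size $\e$. The bodies have arbitrary smooth shapes and a locally periodic initial arrangement. Their volume fraction need not be small. We prove that, as $\e\to0$, the motion is governed by an anisotropic Stokes or Navier-Stokes system coupled with an evolution equation for the microstructure. This justifies the model derived formally by L\'evy and Sanchez-Palencia in 1983. The convergence holds for every finite-energy weak solution, as long as the limit system has a smooth solution. It comes with rates, describes each individual body, and excludes collisions. The proof uses mixed variational formulations of transmission problems, a Bogovskii-type lifting which is uniform in the number of moving interfaces, and a relative energy estimate.

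\medskip\noindent
{\bf Keywords} Anisotropic Stokes and Navier-Stokes systems $\cdot$ concentrated suspensions $\cdot$ transmission problems $\cdot$ evolving microstructure $\cdot$ homogenization.

\noindent
{\bf Mathematics Subject Classification} 35B27 $\cdot$ 35Q30 $\cdot$ 74F10 $\cdot$ 76D07 $\cdot$ 76T20
\end{abstract}

\section{Introduction}

The effective viscosity of a suspension is well understood when the positions of the particles are prescribed. Nunan and Keller \cite{NK} computed it for periodic arrays of spheres, and G\'erard-Varet and Hillairet \cite{GH} analyzed the corrections to Einstein's formula. Duerinckx and Gloria \cite{DG} proved homogenization of the steady Stokes system with separated random inclusions at positive volume fraction (see also \cite{BDG} for active particles).

In a flowing suspension the positions are unknown. Jabin and Otto \cite{JO}, H\"ofer \cite{Ho} and Mecherbet \cite{Me} obtained macroscopic limits for sedimenting particles without inertia. H\"ofer and Schubert \cite{HS} justified Einstein's correction in the dynamics of $N$ spheres whose volume fraction $\phi_N$ satisfies $\phi_N\log N\to0$, and Duerinckx \cite{Du} derived semi-dilute models for non-spherical particles. In all these results the volume fraction tends to zero as $N\to\infty$. H\"ofer, Mecherbet and Schubert \cite{HMS} showed that, even in this regime, the orientations are sensitive to the microscopic arrangement.

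Weak solutions of the Navier-Stokes system coupled with finitely many rigid bodies were constructed in \cite{DE,SST,Fe}. Uniqueness results based on a change of variables were obtained by Glass and Sueur \cite{GS} and by Chemetov, Ne\v casov\'a and Muha \cite{CNM}. Feireisl, Roy and Zarnescu \cite{FRZ} proved that small bodies do not affect the limit flow if their number grows at most logarithmically in their inverse diameter.

For concentrated suspensions, L\'evy and Sanchez-Palencia \cite{LS} considered locally periodic arrangements. By formal two-scale expansions they arrived at an anisotropic fluid whose viscosity tensor is determined by a periodicity cell. The flow deforms this cell, and the bodies move inside it. To our knowledge, it has remained open whether the particle dynamics converges to this model, and no macroscopic limit for freely moving rigid bodies is known at fixed positive volume fraction in dimension $n\ge2$ (see \cite{LM} for a one-dimensional lubrication model).

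Kohr, Mikhailov and Wendland \cite{KMW} studied stationary Dirichlet-transmission problems with a fixed interface. They remove the prescribed divergence and the velocity jump by a Bogovskii-type lifting, and then solve a single mixed variational problem on the whole domain. Their viscosity tensor has to be elliptic only on symmetric matrices with zero trace.

Here we extend this approach to {\it a number of moving interfaces that tends to infinity}, and use it to justify the model of \cite{LS}, with or without inertia, {\it at arbitrary volume fraction}. First, we construct a lifting whose bounds, including that of its time derivative, do not depend on the number of bodies. Next, we solve non-homogeneous transmission problems in the periodicity cell. They define the limit system and yield approximate solutions of high accuracy. Finally, we compare an arbitrary weak solution with an approximate one and obtain the main result, Theorem \ref{main}.

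A direct comparison of the two flows would lose a factor $e^{Ct/\e}$, because a displacement of order $\e$ changes the fluid domain completely. We therefore carry the approximate flow to the true configuration by composition with a diffeomorphism, and restore incompressibility and rigidity by the lifting. The resulting error is controlled by the discrete $H^1$ norm of the displacements, and the Gronwall constant is independent of $\e$. The use of high-order accuracy to pass from $\ell^2$ to $\ell^\infty$ bounds is due to Strang \cite{St} (see \cite{EM} for the dynamic Cauchy-Born rule). Fast variables transported by the mean flow appear in \cite{LS,MPP}.

The periodicity cell may contain any finite number of bodies in any contact-free position, as do the deforming periodic boxes used in simulations of suspensions. We do not treat walls or mixing random initial arrangements, for which the problem remains open.

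\section{Stokes and Navier-Stokes systems with freely moving rigid inclusions}

Let $n\in\{2,3\}$ and $\T=\R^n/\Z^n$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\T)$, and by $\|\cdot\|_s$ the norm of $H^s(\T)$. We write $(\nabla u)_{jk}=\partial_ku_j$ and $\E u=\sym\nabla u$. A dot denotes a time derivative.

Let $B_1,\dots,B_m\subset\R^n$ be closures of bounded smooth domains, each with connected boundary and with centroid at the origin. Let $\rho_1,\dots,\rho_m>0$, and let $f$ be a smooth vector field on $[0,\infty)\times\T$. For $\e^{-1}\in\mathbb N$ the bodies are labelled by $J=(a,i)$, where $a\in\e\Z^n/\Z^n$ and $1\le i\le m$. They occupy the sets
\[
P_J(t)=x_J(t)+\e Q_J(t)B_i,\qquad Q_J(t)\in SO(n).
\]
The density $\rho^\e$ equals $\rho_i$ in $P_{(a,i)}(t)$ and $1$ in the fluid, whose viscosity is $1$.

A parameter $\kappa\in\{0,1\}$ distinguishes the {\it Stokes case} $\kappa=0$ from the {\it Navier-Stokes case} $\kappa=1$. Let $\mathbf H=H^1(\T)^n$ if $\kappa=1$, and let $\mathbf H$ be the subspace of fields with zero mean if $\kappa=0$. In the latter case the total force is balanced by a constant pressure gradient. Let
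\[
\mathbf V(t):=\{\varphi\in\mathbf H:\ \dv\varphi=0,\ \ \E\varphi=0\text{ in every }P_J(t)\}.
\]
The equations of the fluid, the no-slip conditions and Newton's laws for the bodies have the following usual weak form (cf.\ \cite{DE}).

\begin{defn}\label{weak}
A {\it weak solution} on $[0,T']$ consists of Lipschitz functions $x_J,Q_J$, for which the sets $P_J(t)$ are pairwise disjoint, and of a field $u^\e\in L^\infty(0,T';L^2)\cap L^2(0,T';\mathbf H)$, with the following properties for a.e.\ $t$. We have $u^\e(t)\in\mathbf V(t)$ and $u^\e=\dot x_J+\dot Q_JQ_J^\top(x-x_J)$ in $P_J(t)$. The identity
\begin{equation}\label{mom}
\kappa\langle\rho^\e u^\e,\varphi\rangle\Big|_0^t+\int_0^t\Big(2\langle\E u^\e,\E\varphi\rangle-\kappa\langle\rho^\e u^\e,\partial_t\varphi+(u^\e\cdot\nabla)\varphi\rangle\Big)=\int_0^t\langle\rho^\e f,\varphi\rangle
\end{equation}
holds for all $\varphi\in L^\infty(0,T';\mathbf H)$ with $\partial_t\varphi\in L^2(0,T';L^2)$ and $\varphi(\tau)\in\mathbf V(\tau)$ for a.e.\ $\tau$. Moreover,
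\begin{equation}\label{energy}
\frac\kappa2\langle\rho^\e u^\e,u^\e\rangle\Big|_0^t+2\int_0^t\|\E u^\e\|^2\le\int_0^t\langle\rho^\e f,u^\e\rangle .
\end{equation}
If $\kappa=1$, the value of $u^\e$ at $t=0$ is a given field $u^\e_0\in\mathbf V(0)$.
\end{defn}

For $\kappa=0$ this is a smooth system of ordinary differential equations for $(x_J,Q_J)$, uniquely solvable up to the first contact. For $\kappa=1$ we refer to \cite{DE,SST,Fe} for the construction of weak solutions, carried out there for a container. Our estimates apply to every solution in the sense of Definition \ref{weak}.

A {\it microstate} is a tuple $\m=(F,z_1,\dots,z_m,Q_1,\dots,Q_m)$, with $F\in\R^{n\times n}$, $\det F>0$, $z_i\in\R^n$ and $Q_i\in SO(n)$, such that the sets
\[
Fk+z_i+Q_iB_i,\qquad k\in\Z^n,\quad 1\le i\le m,
\]
are pairwise disjoint. The microstates form a manifold $\mathcal M$. The volume fraction of $\m$ is $\sum_i|B_i|/\det F$, and its mean density is
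\[
\varrho(\m):=1+\frac1{\det F}\sum_i(\rho_i-1)|B_i|>0 .
\]

\begin{assumption}\label{data}
$X_0$ is a smooth diffeomorphism of $\T$ such that $X_0-\mathrm{id}$ lifts to a periodic map. The map $\m_0=(F_0,z_{0,i},Q_{0,i}):\T\to\mathcal M$ is smooth, and $F_0\circ X_0=\nabla X_0$. The initial positions are
\[
x_{(a,i)}(0)=X_0(a)+\e z_{0,i}(X_0(a)),\qquad Q_{(a,i)}(0)=Q_{0,i}(X_0(a)).
\]
If $\kappa=1$, a smooth divergence-free field $u_0$ on $\T$ is also given.
\end{assumption}

Thus the lattice, the concentration, and the positions and orientations inside the cell may all vary on the macroscopic scale. Throughout, constants $C$ are independent of $\e$.

\section{Bogovskii-type results for moving interfaces}

We use the following classical result (see \cite{Bo} and \cite[Section III.3]{Ga}).

\begin{proposition}\label{bog}
Let $G$ be a bounded connected Lipschitz domain in $\R^n$ or in a flat torus. Then the divergence operator from $H_0^1(G)^n$ to the space $L^2_0(G)$ of functions with zero mean has a bounded linear right inverse.
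\end{proposition}

\begin{lemma}\label{ext}
Let $B$ be one of the sets $B_i$, and let $\delta>0$. There is a linear operator $\mathcal T$ which maps divergence-free fields $h\in L^2(B)^n$ to divergence-free fields on $\R^n$ supported in the $\delta$-neighbourhood of $B$, such that
\[
\mathcal Th=h-h_B\ \text{ in }B,\qquad \|\mathcal Th\|_{L^2(\R^n)}\le C\|h-h_B\|_{L^2(B)},\qquad\|\mathcal Th\|_{H^1(\R^n)}\le C\|\nabla h\|_{L^2(B)},
\]
where $h_B$ is the mean value of $h$.
\end{lemma}

\begin{proof}
We identify $h-h_B$ with a closed $(n-1)$-form $\omega$. Let $(\vartheta,s)$ be tubular coordinates near $\partial B$, with $s>0$ outside $B$, and let $R_j(\vartheta,s)=(\vartheta,-js)$. We extend $\omega$ to a thin outer collar by $3R_1^*\omega-2R_2^*\omega$. Since $3-2=1$ and $-3+4=1$, the components without $ds$ and those with $ds$ both match on $\partial B$. Hence the extended field $h^e$ is divergence-free, and the extension is bounded in $L^2$ and in $H^1$.

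Let $\chi$ be a cut-off function which equals $1$ near $B$ and vanishes near the outer boundary of the collar. The function $\dv(\chi h^e)=\nabla\chi\cdot h^e$ has zero mean over the collar, which is connected. We obtain $\mathcal Th$ by subtracting from $\chi h^e$ the field that Proposition \ref{bog} assigns to this function in the collar.
\end{proof}

The next lemma is the counterpart of the transmission lifting of \cite{KMW} for many moving bodies.

\begin{lemma}\label{lift}
Let $x_J,Q_J$ be Lipschitz in time, and let the bodies $P_J(t)$ be at mutual distances at least $3\delta\e$. Set $M(t):=\max_J(|\dot x_J|+\e|\dot Q_J|)$. Let $\tilde u$ be a Lipschitz field of $(t,x)$ which is affine in $x$ on each $P_J(t)$, and let $S_J(t):=\E\tilde u|_{P_J(t)}$ be Lipschitz. Set
\[
\beta_0:=\|\dv\tilde u\|+\Big(\e^n\sum_J|S_J|^2\Big)^{1/2}+(1-\kappa)\Big|\int_\T\tilde u\Big| .
\]
Then there is a field $h$, with $\partial_th\in L^2(0,T';L^2)$, such that $\tilde u(t)-h(t)\in\mathbf V(t)$ and
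\begin{align}
\|h\|_1&\le C\beta_0,\label{lift1}\\
\kappa\|\partial_th\|&\le C\Big(\|\partial_t\dv\tilde u\|_{-1}+\e\Big(\e^n\sum_J|\dot S_J|^2\Big)^{1/2}+M\beta_0\Big).\label{lift2}
\end{align}
The constant depends only on $\delta$ and on the shapes $B_i$.
\end{lemma}

\begin{proof}
Let $\xi_J:=Q_J^\top(x-x_J)/\e$. Let $\chi_i$ be a smooth function with values in $[0,1]$, equal to $1$ near $B_i$ and supported in its $\delta$-neighbourhood. We define
\begin{gather*}
h_1:=\sum_J\chi_i(\xi_J)S_J(x-x_J),\qquad h_2:=\nabla\Delta^{-1}\dv(\tilde u-h_1),\\
h_3:=\sum_JQ_J(\mathcal T\hat h_J)(\xi_J),\qquad\text{where }\ \hat h_J(\xi):=Q_J^\top h_2(x_J+\e Q_J\xi).
\end{gather*}
The terms of each sum have disjoint supports. The field $\tilde u-h_1$ is rigid on each body. Hence $h_2$ is divergence-free there, and $h_3$ is well defined. The field $h_2-h_3$ is constant on each body, and $\dv h_3=0$. Thus, for $h:=h_1+h_2-h_3$, the field $\tilde u-h$ is divergence-free and rigid on the bodies. If $\kappa=0$, we add to $h$ the constant which makes the mean of $\tilde u-h$ zero.

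Clearly $\|h_1\|_1+\|h_2\|_1\le C\beta_0$. Lemma \ref{ext} and scaling give
\begin{equation}\label{h3}
\e^{-1}\|h_3\|+\|\nabla h_3\|\le C\|\nabla h_2\| ,
\end{equation}
and \eqref{lift1} follows.

On the supports we have $|x-x_J|\le C\e$ and $|\partial_t\xi_J|\le CM/\e$. Therefore $\|\partial_th_1\|$ is bounded by the last two terms in \eqref{lift2}, and
\[
\|\partial_th_2\|\le C(\|\partial_t\dv\tilde u\|_{-1}+\|\partial_th_1\|).
\]
The field $\partial_t\hat h_J$ is divergence-free in $B_i$. Up to a constant vector, which $\mathcal T$ annihilates, it is bounded by
\[
|\partial_th_2|+CM|\nabla h_2|+C\e^{-1}M|h_2-(h_2)_{P_J}| .
\]
We use the $L^2$ bound of $\mathcal T$ and the Poincar\'e inequality on $P_J$. The terms in which the derivative falls on $Q_J$ or $\xi_J$ are estimated by \eqref{h3}. This gives $\|\partial_th_3\|\le C(\|\partial_th_2\|+M\|\nabla h_2\|)$, and hence \eqref{lift2}.
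\end{proof}

\section{Transmission problems in the periodicity cell and the anisotropic limit system}

\subsection{Mixed variational formulation of the non-homogeneous cell problem}

Let $\m\in\mathcal M$. The cell $\R^n/F\Z^n$, with variable $\eta$, consists of the bodies $\mathcal P_i=z_i+Q_iB_i$ and of the fluid part $\mathcal F$. The set $\mathcal F$ is connected, because the bodies are disjoint and have connected boundaries. We denote by $\av{\cdot}$ the mean value over the cell, by $\nu$ the normal to $\partial\mathcal P_i$, and by $[\cdot]$ the jump across it.

Let $A$ be a matrix with zero trace. The unknowns are periodic fields $w,p$ in $\mathcal F$, symmetric matrix fields $\sigma_i$ in $\mathcal P_i$, vectors $V_i$, skew-symmetric matrices $W_i$, and constants $\lambda\in\R$, $\Lambda\in\R^n$. We write
\[
(\mathsf w,\sigma):=\begin{cases}\big(w,\ 2\sym(A+\nabla w)-pI\big)&\text{in }\mathcal F,\\
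\big(V_i+W_i(\eta-z_i)-A\eta,\ \sigma_i\big)&\text{in }\mathcal P_i,\end{cases}
\]
and consider the transmission problem
\begin{equation}\label{cell}
\left\{\begin{array}{ll}
\dv w=g_1+\lambda&\text{in }\mathcal F,\\
\dv\sigma=g_2+\Lambda&\text{in }\mathcal F\text{ and in each }\mathcal P_i,\\
{[\mathsf w]}=g_3,\quad[\sigma]\nu=g_4&\text{on each }\partial\mathcal P_i,\\
\av{\mathsf w}=g_5.
\end{array}\right.
\end{equation}
A function is called {\it piecewise smooth} if it is smooth up to the interfaces from each side.

\begin{lemma}\label{cellsolve}
For all $A$ and all piecewise smooth data, problem \eqref{cell} has a piecewise smooth solution. The quantities $\mathsf w,V_i,W_i,\lambda,\Lambda$ and the trace-free part of $\av\sigma$ are unique, while the trace of $\av\sigma$ can be prescribed. The solution can be chosen linear in the data, and smooth in $\m$ and in any parameters on which the data depend smoothly.
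\end{lemma}

\begin{proof}
The divergence theorem in $\mathcal F$ determines $\lambda$, and the balance of the total force on the cell determines $\Lambda$. By Proposition \ref{bog} and the trace theorem, there is a field which equals $-A\eta$ in the bodies, has jump $g_3$, and has divergence $g_1+\lambda$ in $\mathcal F$.

Let $\mathcal X$ be the space of periodic $H^1$ fields which are rigid on the bodies, modulo constants. After subtracting this lifting from $\mathsf w$, we seek $(w^*,p)\in\mathcal X\times L_0^2(\mathcal F)$ such that
\[
\int_{\mathcal F}(2\E w^*:\E\varphi-p\dv\varphi)=\ell(\varphi)\quad\forall\,\varphi\in\mathcal X,\qquad\int_{\mathcal F}q\dv w^*=0\quad\forall\,q\in L_0^2(\mathcal F).
\]
The functional $\ell$ collects $A,g_2+\Lambda,g_4$ and the lifting. It vanishes on constants by the choice of $\Lambda$. Korn's inequality gives coercivity, and Proposition \ref{bog} gives the inf-sup condition. So this mixed problem is uniquely solvable. The additive constant in $w^*$ is fixed by $g_5$.

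The pair $(w,p)$ solves a Stokes system with smooth Dirichlet data, and is therefore smooth in $\overline{\mathcal F}$. Test fields which equal a rigid motion on one body and vanish on the others give the balance of force and torque on that body. These are the solvability conditions of the traction problem for $\sigma_i=\E\xi_i$ in $\mathcal P_i$, which provides a smooth $\sigma_i$. The integral of any symmetric $\sigma_i$ is determined by its divergence and its traction, as one sees by testing with linear fields. A constant multiple of $I$ can be added to $\sigma$ throughout the cell.

Finally, cells with nearby $\m$ are mapped to a fixed cell by diffeomorphisms which are rigid on the bodies and smooth in $\m$. The two uniquely solvable problems above then become smooth families of isomorphisms between Sobolev spaces of any order. Their inverses are smooth in the parameters.
\end{proof}

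\subsection{The anisotropic system with evolving microstructure}

Let $g_1,\dots,g_5$ vanish. Then $\lambda=0$ and $\Lambda=0$. We denote the field $\mathsf w$ by $\mathsf w_A(\m;\eta)$, the trace-free part of $\av\sigma$ by $\A(\m)A$, and we set
\[
\mathcal V(\m)A:=(AF,\ V_1,\dots,V_m,\ W_1Q_1,\dots,W_mQ_m).
\]
This vector is tangent to $\mathcal M$. Testing \eqref{cell} with $\mathsf w_{A'}$ gives
\[
\A(\m)A:A'=2\av{\sym(A+\nabla\mathsf w_A):\sym(A'+\nabla\mathsf w_{A'})} .
\]
Hence $\A(\m)$ is symmetric, depends only on $\sym A$, and satisfies
\begin{equation}\label{ell}
\A(\m)S:S\ge2|S|^2\qquad\text{for all symmetric $S$ with zero trace}.
\end{equation}
This is the ellipticity condition of \cite{KMW}. The limit system is
\begin{equation}\label{macro}
\left\{\begin{array}{l}
\kappa\varrho(\m)\big(\partial_tu+(u\cdot\nabla)u\big)-\dv\big(\A(\m)\E u\big)+\nabla\pi=\varrho(\m)f+c(t),\\
\dv u=0,\qquad u(t)\in\mathbf H,\\
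\partial_t\m+(u\cdot\nabla)\m=\mathcal V(\m)\nabla u,\\
\m(0)=\m_0,\qquad u(0)=u_0\ \text{ if }\kappa=1 .
\end{array}\right.
\end{equation}
Here $c=0$ if $\kappa=1$, and $c(t)\in\R^n$ is an unknown if $\kappa=0$. The following result is proved in Appendix \ref{app}.

\begin{theorem}\label{wp}
Let Assumption $\ref{data}$ hold.
\begin{itemize}
\item[$(i)$] System \eqref{macro} has a unique maximal smooth solution $(u,\m)$ on $[0,T_*)\times\T$, with $T_*>0$. If $T_*<\infty$, then either $\m$ leaves every compact subset of $\mathcal M$, or $\|\m\|_3+\kappa\|u\|_3$ is unbounded.
\item[$(ii)$] Let $T<T_*$. The linearization of \eqref{macro} at this solution, with zero initial data and arbitrary smooth sources in the momentum and microstate equations, has a smooth solution on $[0,T]\times\T$.
\end{itemize}
\end{theorem}

From now on $T<T_*$ is fixed. We define the flow $X$ by $\dot X=u(t,X)$, $X(0)=X_0$. If $\kappa=1$, we also need the initial corrector
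\[
w_0^\e(x):=\mathsf w_{\nabla u_0(x)}\big(\m_0(x);\,F_0(x)X_0^{-1}(x)/\e\big).
\]

\section{Approximate solutions of the system with moving inclusions}

\begin{lemma}\label{approx}
Let Assumption $\ref{data}$ hold. For small $\e$ there are, on $[0,T]$, motions $(\bar x_J,\bar Q_J)$ with the prescribed initial values, a Lipschitz field $\bar u$, a symmetric matrix field $\bar\sigma$, and a vector $\bar c(t)$, equal to zero if $\kappa=1$, with the following properties. Here $\bar P_J$ and $\bar\rho$ denote the corresponding bodies and density.
\begin{itemize}
\item[$(i)$] $\bar x_{(a,i)}=X^\e(t,a)+\e z_i^\e(t,a)$ and $\bar Q_{(a,i)}=Q_i^\e(t,a)$, where
\[
(X^\e,z_i^\e,Q_i^\e)=(X,z_i\circ X,Q_i\circ X)+O(\e)\quad\text{in every }C^k([0,T]\times\T).
\]
\item[$(ii)$] $\bar u=\dot{\bar x}_J+\dot{\bar Q}_J\bar Q_J^\top(x-\bar x_J)$ in $\bar P_J$. Outside the bodies, $\bar\sigma-2\E\bar u$ is a multiple of $I$.
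\item[$(iii)$] $|\nabla\bar u|+|\partial_t\bar u|+|\bar\sigma|+|\bar c|\le C$ and $|\bar u-u|\le C\e$. Moreover,
\[
2\|\E\bar u\|^2=\langle\A(\m)\E u,\E u\rangle+O(\e),
\]
and $|\bar u(0)-u_0-\e w_0^\e|\le C\e^2$ if $\kappa=1$.
\item[$(iv)$] $\|\dv\bar u\|+\|\partial_t\dv\bar u\|_{-1}+(1-\kappa)|\int_\T\bar u|\le C\e^2$.
\item[$(v)$] For all $\varphi\in H^1(\T)^n$,
\[
\big|\kappa\langle\bar\rho(\partial_t\bar u+(\bar u\cdot\nabla)\bar u),\varphi\rangle+\langle\bar\sigma,\nabla\varphi\rangle-\langle\bar\rho f+\bar c,\varphi\rangle\big|\le C\e^2\|\varphi\|_1 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1. The two-scale equations.}
All unknowns below are smooth in $\e$ near $0$, and we omit the superscript $\e$ in this proof. They are:
\begin{itemize}
\item a divergence-free field $U(t,x)$ with $U(t)\in\mathbf H$, and a vector $c(t)$, equal to zero if $\kappa=1$;
\item functions $z_i,Q_i,\lambda,\Lambda$ of $(t,a)\in[0,T]\times\T$, with $Q_i\in SO(n)$;
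\item functions $w,p$ and symmetric matrices $\sigma_i$ of $(t,a,y)\in[0,T]\times\T\times\T$.
\end{itemize}
Let $X$ be the flow of $U$ starting from $X_0$, and let $F=\nabla_aX$, $A=(\nabla U)\circ X$. A function of $(t,a,y)$ will be evaluated at $a=X^{-1}(t,x)$, $y=a/\e$. Under this substitution $\e\nabla_x$ becomes
\[
\nabla^\e g:=(\nabla_yg+\e\nabla_ag)F^{-1},
\]
and we define $\dv^\e$ accordingly. For $y\in\R^n$ put $a'=a-\e y$ and
\begin{align*}
b_i&:=Q_i(a')^\top\Big(\frac{X(a)-X(a')}{\e}-z_i(a')\Big),\\
w_i&:=\frac{\dot X(a')-\dot X(a)}{\e}+\dot z_i(a')+\dot Q_i(a')b_i .
\end{align*}
Both functions are smooth across $\e=0$. The point $X(a)$ belongs to the body $X(a')+\e z_i(a')+\e Q_i(a')B_i$ exactly when $b_i\in B_i$. In that case the velocity of the body at this point is $\dot X(a)+\e w_i$. Since $\nabla^\e a'=0$ and rigid motions are divergence-free, we have $\dv^\e w_i=0$.

Let $\mathcal P_i^\e(t,a)$ be the projection of $\{y:b_i\in B_i\}$ to $\T$, and let $\mathcal F^\e(t,a)$ be the complement of their union. For small $\e$ the sets $\mathcal P_i^\e$ are disjoint and depend smoothly on $(t,a,\e)$. Let $\nu^\e=\nabla^\e(d_i\circ b_i)$, where $d_i$ is the signed distance to $\partial B_i$. We set
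\[
(\mathsf w,\sigma,\rho):=\begin{cases}\big(w,\ 2\sym(A+\nabla^\e w)-pI,\ 1\big)&\text{in }\mathcal F^\e,\\ (w_i,\ \sigma_i,\ \rho_i)&\text{in }\mathcal P_i^\e,\end{cases}
\]
and
\[
G:=\kappa\rho\big(\ddot X+\e\partial_t\mathsf w+\e(A+\nabla^\e\mathsf w)\mathsf w\big)-\rho f(t,X)-c .
\]
The expression in parentheses is the material derivative of the velocity $\dot X+\e\mathsf w$. With $\av\cdot$ now denoting the mean in $y$, we consider the equations
\begin{gather}
\dv^\e w=\lambda\ \text{ in }\mathcal F^\e,\qquad[\mathsf w]=0\ \text{ on }\partial\mathcal P_i^\e,\qquad\av{\mathsf w}=0,\label{e1}\\
\dv^\e\sigma-\e G=\Lambda\ \text{ in }\mathcal F^\e\text{ and in }\mathcal P_i^\e,\qquad[\sigma]\nu^\e=0\ \text{ on }\partial\mathcal P_i^\e,\label{e2}\\
\dv_x\av\sigma=\av G.\label{e3}
\end{gather}

At $\e=0$, in the variable $\eta=Fy$, we have
\[
b_i=Q_i^\top(\eta-z_i),\qquad w_i=\dot z_i+\dot Q_iQ_i^\top(\eta-z_i)-A\eta .
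\]
Thus \eqref{e1}-\eqref{e2} reduce to \eqref{cell} with vanishing $g_1,\dots,g_5$ and with $V_i=\dot z_i$, $W_i=\dot Q_iQ_i^\top$. Equation \eqref{e3} reduces to the momentum equation in \eqref{macro} if $\av\sigma=\A A-\pi I$. We start from the solution of \eqref{macro} and its cell solutions, extended smoothly across the interfaces. All residuals of \eqref{e1}-\eqref{e3} are then $O(\e)$.

\smallskip
{\it Step 2. Improvement of the order.}
Suppose that all residuals are $O(\e^k)$, $k\ge1$. Being smooth, they have smooth leading coefficients on the limiting regions and interfaces. We add $\e^k$ times a smooth variation, denoted by $\delta$, to each unknown. For $Q_i$ this means multiplication by the exponential of $\e^k$ times a skew-symmetric matrix. The variations of $z_i,Q_i$, and of $U$ if $\kappa=1$, are required to vanish at $t=0$.

The leading coefficients change by the linearization of the equations at $\e=0$, which includes the displacement of the interfaces. This displacement does not affect the interior residuals. Indeed, their Taylor coefficients in $\e$ of order less than $k$ vanish on the limiting regions, and hence to infinite order at the interfaces.

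We choose the variations so that the leading coefficients cancel. Write $\m=(F,z_i,Q_i)$. For fixed $(t,a)$ and given $(\delta\m,\delta A)$, the resulting form of \eqref{e1}-\eqref{e2} is a problem \eqref{cell}, whose unknown rigid velocities are $\delta\dot z_i$ and $\delta(\dot Q_iQ_i^\top)$. By Lemma \ref{cellsolve}, it is solved by the sum of three terms: the derivative of the cell solution in the direction $(\delta\m,\delta A)$, a smooth particular solution for the leading coefficients, and an arbitrary stress $-\delta\pi(t,a)I$. Together with $\dot F=AF$, this gives the conditions
\[
\delta\dot\m=\delta\big(\mathcal V(\m)A\big)+g,\qquad\delta\av\sigma=\delta\big(\A(\m)A\big)-\delta\pi I+g',
\]
where $g,g'$ are known smooth functions. The function $g$ is tangent to $\mathcal M$ and has zero $F$-component.

Inserting the second relation in the linearization of \eqref{e3}, we obtain the linearization of \eqref{macro} with smooth sources, written in Lagrangian variations. The Lagrangian and Eulerian variations of a function differ by $\delta X\cdot\nabla_x$ of that function. They therefore agree for an equation which the base solution satisfies identically. So Theorem \ref{wp}(ii) provides the required variations, and the new residuals are $O(\e^{k+1})$.

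\smallskip
{\it Step 3. Removal of $\lambda$ and $\Lambda$.}
We stop when all residuals are $O(\e^3)$. We then change $w$ by $\e^3$ times a smooth function so that $[\mathsf w]=0$ holds exactly. The other residuals remain $O(\e^3)$.

Since $F$ does not depend on $y$, the mean in $y$ of the distribution $\dv^\e g$ equals $\e\dv_x\av g$ for every piecewise smooth $g$. This distribution includes an interface term with density proportional to $[g]\nu^\e$. Taking $g=\mathsf w$ and using \eqref{e1}, we get $\lambda=O(\e^3)$. Taking $g=\sigma$ and using \eqref{e2}-\eqref{e3}, we get $\Lambda=O(\e^3)$.

\smallskip
{\it Step 4. Conclusion.}
We set $\bar u=U+\e\mathsf w$, $\bar\sigma=\sigma$ and $\bar c=c$, with $a=X^{-1}(t,x)$ and $y=a/\e$. For a lift $y$ of $a/\e$ we have $a'\in\e\Z^n$, so (i) and (ii) hold. The pointwise bounds in (iii) follow because $\mathsf w$ is Lipschitz in $(t,a,y,\e)$. For piecewise smooth $g$, freezing the slow variable on each cube of side $\e$ gives
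\[
\int_\T g(a,a/\e,\e)\,da=\int_\T\av{g(a,\cdot,0)}\,da+O(\e).
\]
This yields the formula for $\|\E\bar u\|^2$ and the bound for $\int_\T\bar u$.

The function $\dv\bar u$ is $\e^3$ times a piecewise smooth two-scale function. Hence its time derivative is the sum of a function of size $O(\e^2)$ and a measure on the interfaces with density $O(\e^3)$. By \eqref{e2}, the same holds for $\dv\bar\sigma-G$. The scaled trace inequality
\[
\sum_J\int_{\partial\bar P_J}|\varphi|\le C\e^{-1}\|\varphi\|_1
\]
now gives (iv) and (v).
\end{proof}

\section{Convergence of weak solutions to the anisotropic Stokes and Navier-Stokes systems}

\subsection{Transfer of the approximate solution to the true configuration}

Consider a weak solution on $[0,T']$, $T'\le T$. By Lemma \ref{approx}(i), and since $\m([0,T]\times\T)$ is compact in $\mathcal M$, there is $\delta>0$ such that the bodies $\bar P_J(t)$ are at mutual distances at least $6\delta\e$ for small $\e$.

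Let $\chi_i$ be as in the proof of Lemma \ref{lift}. Let $\vartheta\in C_c^\infty(\R^n)$ satisfy $\vartheta\ge0$ and $\sum_{k\in\Z^n}\vartheta(\cdot-k)=1$. For $J=(a,i)$ we put
\[
\bar\chi_J:=\chi_i\Big(\frac{\bar Q_J^\top(x-\bar x_J)}\e\Big),\qquad
\psi_J:=\bar\chi_J+\frac1m\Big(1-\sum_K\bar\chi_K\Big)\vartheta\Big(\frac{(X^\e)^{-1}(t,x)-a}\e\Big).
\]
The functions $\psi_J$ form a partition of unity, with $\psi_J=1$ on $\bar P_J$ and $|\nabla\psi_J|+|\partial_t\psi_J|\le C/\e$. There is $C_1\ge1$ such that two supports can meet only if the lattice labels are within distance $C_1\e$. We write $J\sim K$ for labels within this distance. This relation is independent of time, and each $J$ has boundedly many neighbours.

Let $d_J:=x_J-\bar x_J$ and $q_J:=Q_J-\bar Q_J$. We measure the distance between the two configurations by
\begin{equation}\label{dist}
\dd^2:=\e^n\sum_J\big(|d_J|^2+|q_J|^2\big)+\e^{n-2}\sum_{J\sim K}|d_J-d_K|^2 .
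\end{equation}
Let $\sv$ be the same norm of $(\dot d_J,\dot q_J)$, and let $\beta:=\dd+\e^2$. Then
\begin{equation}\label{ddot}
\dd(t)\le\int_0^t\sv .
\end{equation}

\begin{lemma}\label{transfer}
Let $\e$ be small, and suppose that $\dd\le\e^{7/4}$ on $[0,t_0]$. Then there is a field $v$, admissible as a test function in \eqref{mom} on $[0,t_0]$, such that the following estimates hold for a.e.\ $t$, with $e:=u^\e-v$:
\begin{gather}
\|v-\bar u\|+\big|\|\E v\|-\|\E\bar u\|\big|\le C\beta,\label{t1}\\
\sv\le C(\|e\|_1+\beta),\label{t2}\\
\big|\kappa\langle\rho^\e(\partial_tv+(u^\e\cdot\nabla)v),e\rangle+2\langle\E v,\E e\rangle-\langle\rho^\e f,e\rangle\big|
\le C\big(\beta+\kappa\|e\|+\beta\|e\|_1\big)\|e\|_1 .\label{t3}
\end{gather}
Estimate \eqref{t1} holds for every $t$.
\end{lemma}

\begin{proof}
{\it Step 1. A diffeomorphism.}
Let
\[
r_J(x):=d_J+q_J\bar Q_J^\top(x-\bar x_J),\qquad\Psi(t,x):=x+\sum_J\psi_Jr_J .
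\]
On $\bar P_J$ the map $\Psi$ is the rigid motion which sends $\bar P_J$ to $P_J$. On the support of $\psi_K$ we may write $\sum_Jr_J\otimes\nabla\psi_J=\sum_J(r_J-r_K)\otimes\nabla\psi_J$, and likewise for $\partial_t\psi_J$. There we have
\[
|r_J-r_K|\le|d_J-d_K|+C\e(|q_J|+|q_K|).
\]
Since $\dot{\bar x}_J$ and $\dot{\bar Q}_J$ are bounded, and $n\le3$, we obtain
\begin{equation}\label{Psi}
\|\Psi-\mathrm{id}\|_1\le C\dd,\qquad\|\partial_t\Psi\|\le C(\dd+\sv),\qquad|\nabla\Psi-I|\le C\e^{-n/2}\dd\le C\e^{1/4}.
\end{equation}
Thus $\Psi(t,\cdot)$ is a diffeomorphism of $\T$, and the bodies $P_J$ are at mutual distances at least $3\delta\e$.

Write $g^\Psi:=g\circ\Psi^{-1}$, so that $\rho^\e=\bar\rho^\Psi$. The field $\tilde u:=\bar u^\Psi$ and its gradient are bounded. The chain rule, the bound on $\nabla\bar u$, and \eqref{Psi} give
\begin{equation}\label{chain}
\|\tilde u-\bar u\|+\|\nabla\tilde u-(\nabla\bar u)^\Psi\|\le C\dd,\qquad\|\partial_t\tilde u-(\partial_t\bar u)^\Psi\|\le C(\dd+\sv).
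\end{equation}

\smallskip
{\it Step 2. The lifting.}
In $P_J$ we have $\tilde u=\dot{\bar x}_J+\dot{\bar Q}_JQ_J^\top(x-x_J)$. As $\dot{\bar Q}_J\bar Q_J^\top$ is skew-symmetric,
\[
S_J=\sym(\dot{\bar Q}_Jq_J^\top),\qquad|S_J|\le C|q_J|,\qquad|\dot S_J|\le C(|q_J|+|\dot q_J|).
\]
By \eqref{chain} and Lemma \ref{approx}(iv), the quantity $\beta_0$ of Lemma \ref{lift} is at most $C\beta$.

Let $\zeta\in H^1(\T)$. Using \eqref{chain}, a change of variables, and the boundedness of $\partial_t\bar u$, we find
\[
\big|\langle\partial_t\tilde u,\nabla\zeta\rangle-\langle\partial_t\bar u,\nabla(\zeta\circ\Psi)\rangle\big|\le C(\dd+\sv)\|\nabla\zeta\| .
\]
Hence $\|\partial_t\dv\tilde u\|_{-1}\le C(\beta+\sv)$ by Lemma \ref{approx}(iv). Furthermore, $M\le C+C\e^{-n/2}\sv$ and $\e^{-n/2}\beta\le C$, so that $M\beta\le C(\beta+\sv)$. Lemma \ref{lift} therefore gives $v:=\tilde u-h\in\mathbf V(t)$ with
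\begin{equation}\label{h}
\|h\|_1\le C\beta,\qquad\kappa\|\partial_th\|\le C(\beta+\sv).
\end{equation}
Together with \eqref{Psi} and \eqref{chain}, this proves \eqref{t1}.

In $P_J$ the field $u^\e-\tilde u=e-h$ has mean value $\dot d_J$ and gradient $\dot q_JQ_J^\top$. Neighbouring bodies lie in a common ball of radius $C\e$, and these balls have bounded overlap. The Poincar\'e inequality on them gives $\sv\le C\|e-h\|_1$, which implies \eqref{t2}.

\smallskip
{\it Step 3. The residual.}
We take $\varphi=e\circ\Psi$ in Lemma \ref{approx}(v). This field need not be divergence-free or rigid on the bodies, because $\bar\sigma$ contains the multipliers of both constraints. We change variables. The functions $\bar\sigma,\bar u,\nabla\bar u,\partial_t\bar u,\bar c$ and $\nabla f$ are bounded, so each error is estimated by $C\|\Psi-\mathrm{id}\|_1\|e\|_1$.

Since $e\in\mathbf V(t)$, Lemma \ref{approx}(ii) gives $\bar\sigma^\Psi:\nabla e=2(\E\bar u)^\Psi:\E e$, and we also have $\langle\bar c,e\rangle=0$. Consequently,
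\begin{equation}\label{res}
\big|\kappa\langle\rho^\e(\partial_t\bar u+(\bar u\cdot\nabla)\bar u)^\Psi,e\rangle+2\langle(\E\bar u)^\Psi,\E e\rangle-\langle\rho^\e f,e\rangle\big|\le C\beta\|e\|_1 .
\end{equation}
By \eqref{chain}, \eqref{h} and \eqref{t2},
\[
\|\E v-(\E\bar u)^\Psi\|\le C\beta,\qquad\kappa\|\partial_tv-(\partial_t\bar u)^\Psi\|\le C(\beta+\|e\|_1).
\]
Finally, since $u^\e=\tilde u+e-h$,
\[
(u^\e\cdot\nabla)v-(\tilde u\cdot\nabla)\tilde u=((e-h)\cdot\nabla)\tilde u-(\tilde u\cdot\nabla)h-((e-h)\cdot\nabla)h .
\]
The first two terms on the right have $L^2$ norm at most $C(\|e\|+\beta)$. By the embedding $H^1\subset L^4$, the product of the third with $e$ has $L^1$ norm at most $C\beta(\|e\|_1+\beta)\|e\|_1$. In addition, $\|(\tilde u\cdot\nabla)\tilde u-((\bar u\cdot\nabla)\bar u)^\Psi\|\le C\dd$. These estimates and \eqref{res} give \eqref{t3}.
\end{proof}

\subsection{The homogenization result}

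In the next statement the positions are lifted to $\R^n$, with $x_{(a+l,i)}=x_{(a,i)}+l$ for $l\in\Z^n$.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$ and $\kappa\in\{0,1\}$, and let Assumption $\ref{data}$ hold. Let $(u,\m)$, with $\m=(F,z_i,Q_i)$, be the solution of \eqref{macro}, and let $T<T_*$. If $\kappa=1$, assume that $u_0^\e\in\mathbf V(0)$ satisfies
\begin{equation}\label{prep}
\|u_0^\e-u_0-\e w_0^\e\|\le C_0\e^2 .
\end{equation}
Then there are $\e_0,C>0$ such that, for $\e<\e_0$, every weak solution on an interval $[0,T']$, $T'\le T$, has the following properties.
\begin{itemize}
\item[$(i)$] The bodies stay at mutual distances at least $\e/C$. In particular, no first contact can occur in $[0,T]$.
\item[$(ii)$] The velocity and the dissipation satisfy
\[
\|u^\e-u\|_{L^2(0,T';L^2)}+\kappa\|u^\e-u\|_{L^\infty(0,T';L^2)}+\int_0^{T'}\big|2\|\E u^\e\|^2-\langle\A(\m)\E u,\E u\rangle\big|\le C\e .
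\]
\item[$(iii)$] For all $t\le T'$, all labels $a,i,j$, and all $k\in\Z^n$ with $|k|\le1$,
\begin{gather*}
|x_{(a,i)}-X(t,a)|\le C\e,\\
|Q_{(a,i)}-Q_i|+\Big|\frac{x_{(a+\e k,j)}-x_{(a,i)}}\e-(Fk+z_j-z_i)\Big|\le C\e^{2-n/2},
\end{gather*}
where $F,z_i,z_j,Q_i$ are evaluated at $(t,X(t,a))$.
\end{itemize}
Fields $u_0^\e\in\mathbf V(0)$ satisfying \eqref{prep} exist for every $u_0$, with a suitable $C_0$. If $u_0=0$, one may take $u_0^\e=0$.
\end{theorem}

\begin{proof}
The function $\dd$ is continuous and $\dd(0)=0$. Let $[0,t_0]\subseteq[0,T']$ be the maximal interval on which $\dd\le\e^{7/4}$. Let $v$ and $e$ be given by Lemma \ref{transfer}.

If $\kappa=1$, then by \eqref{t1} and Lemma \ref{approx}(iii) the field $v(0)\in\mathbf V(0)$ differs from $u_0+\e w_0^\e$ by $O(\e^2)$ in $L^2$. This field depends only on $\bar u(0)$ and on the initial positions. So data satisfying \eqref{prep} exist, and $\kappa\|e(0)\|\le C\e^2$. For $u_0=0$ we have $w_0^\e=0$.

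The bodies move with $u^\e$, so $\partial_t\rho^\e+\dv(\rho^\e u^\e)=0$. It follows that
\[
\frac12\langle\rho^\e v,v\rangle\Big|_0^t=\int_0^t\langle\rho^\e v,\partial_tv+(u^\e\cdot\nabla)v\rangle .
\]
We multiply this identity by $\kappa$, add \eqref{energy}, and subtract \eqref{mom} with $\varphi=v$. The result is
\[
\frac\kappa2\langle\rho^\e e,e\rangle\Big|_0^t+2\int_0^t\|\E e\|^2\le-\int_0^t\Big(\kappa\langle\rho^\e(\partial_tv+(u^\e\cdot\nabla)v),e\rangle+2\langle\E v,\E e\rangle-\langle\rho^\e f,e\rangle\Big).
\]
Since $e\in\mathbf H$ is divergence-free, $\|e\|_1^2\le C(\|\E e\|^2+\kappa\|e\|^2)$. We apply \eqref{t3} and Young's inequality. The term $C\beta\|e\|_1^2$ is absorbed for small $\e$, and we obtain
\[
\kappa\|e(t)\|^2+\int_0^t\|e\|_1^2\le C\e^4+C\int_0^t\big(\kappa\|e\|^2+\dd^2\big).
\]
By \eqref{ddot} and \eqref{t2},
\[
\dd(t)^2\le C\e^4+C\int_0^t\big(\|e\|_1^2+\dd^2\big).
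\]
Gronwall's inequality now gives
\begin{equation}\label{final}
\dd(t)^2+\kappa\|e(t)\|^2+\int_0^t\|e\|_1^2\le C\e^4\qquad\text{for a.e. }t\le t_0,
\end{equation}
where $C$ is independent of $t_0$ and of the weak solution. For small $\e$ this implies $\dd\le\frac12\e^{7/4}$ on $[0,t_0]$. Hence $t_0=T'$.

Assertion (i) follows from \eqref{Psi}. Assertion (ii) follows from \eqref{final}, \eqref{t1} and Lemma \ref{approx}(iii).

To prove (iii), note that \eqref{dist} and \eqref{final} give
\[
|q_J|+\e^{-1}|d_J-d_K|\le C\e^{2-n/2}\qquad\text{for }J\sim K .
\]
The vector $d_J$ is the mean of $\Psi-\mathrm{id}$ over $\bar P_J$. By \eqref{Psi} and the embedding $H^1\subset L^6$, we get $|d_J|\le C\e^{2-n/6}\le C\e$. It remains to apply Lemma \ref{approx}(i).
\end{proof}

\appendix
\section{Well-posedness of the anisotropic system with evolving microstructure}\label{app}

\begin{proof}[Proof of Theorem \ref{wp}]
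We extend $\varrho,\A,\mathcal V$ smoothly to a Euclidean neighbourhood of $\mathcal M$, keeping the positivity of $\varrho$, the symmetry of $\A$, and \eqref{ell}. Solutions starting in $\mathcal M$ remain there, because $\mathcal V(\m)A$ is tangent to $\mathcal M$.

For a given $\m$, consider the linear problem
\begin{equation}\label{lin}
\kappa\varrho(\m)\partial_tv-\dv(\A(\m)\E v)+\nabla q=g+c,\qquad\dv v=0,\qquad v\in\mathbf H .
\end{equation}
The matrix $\E v$ has zero trace. Hence \eqref{ell} and Korn's inequality give unique solvability, by the Lax-Milgram lemma if $\kappa=0$ and by the Galerkin method if $\kappa=1$.

Let $s\ge3$. The constants below depend on $\|\m\|_s$ and on a compact set containing the range of $\m$. We apply $\partial^\alpha$, $|\alpha|\le s$, and test with $\partial^\alpha v$. Using $\|[\partial^\alpha,\A]\E v\|\le C\|v\|_s$ and interpolation, we get
\begin{equation}\label{a1}
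\|v\|_{s+1}\le C\big(\|g\|_{s-1}+\kappa\|\partial_tv\|_{s-1}+\kappa\|v\|\big).
\end{equation}
If $\kappa=1$, we also apply $\partial^\alpha$, $|\alpha|\le s-1$, and test with $\partial_t\partial^\alpha v$. The pressure drops out, and
\[
\|\dv([\partial^\alpha,\A]\E v)\|\le C\|v\|_s,\qquad\|[\partial^\alpha,\varrho]\partial_tv\|\le C\|\partial_tv\|_{s-2}.
\]
The second commutator contains fewer than $|\alpha|$ derivatives of $\partial_tv$. It is absorbed by summing with suitable weights $\gamma_\alpha>0$. The quantity $N_s:=\|v\|^2+\sum_\alpha\gamma_\alpha\langle\A\E\partial^\alpha v,\E\partial^\alpha v\rangle$ is equivalent to $\|v\|_s^2$ and satisfies
\begin{equation}\label{a2}
\frac d{dt}N_s+C^{-1}\|\partial_tv\|_{s-1}^2\le C\|g\|_{s-1}^2+C(1+\|\partial_t\m\|_{L^\infty})\|v\|_s^2 .
\end{equation}
For the last equation in \eqref{macro}, the usual transport estimates read
\begin{equation}\label{a3}
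\frac d{dt}\|\m\|_s\le C\|u\|_{s+1},\qquad\|\partial_t\m\|_{L^\infty}\le C\|u\|_3 .
\end{equation}

(i) Given $(u^j,\m^j)$, let $u^{j+1}$ solve \eqref{lin} with $\m=\m^j$ and $g=\varrho(\m^j)(f-\kappa(u^j\cdot\nabla)u^j)$. Then solve
\[
\partial_t\m^{j+1}+(u^{j+1}\cdot\nabla)\m^{j+1}=\mathcal V(\m^j)\nabla u^{j+1}.
\]
By \eqref{a1}-\eqref{a3} with $s=3$, on a short time interval $\m^j$ stays in a fixed compact set, the pair $(\m^j,\kappa u^j)$ is bounded in $L^\infty H^3$, $u^j$ is bounded in $L^2H^4$, and $\kappa\partial_tu^j$ is bounded in $L^2H^2$. In particular, $\nabla u^j$, $\nabla\m^j$ and $\kappa\partial_tu^j$ are bounded in $L^2L^\infty$.

The basic energy estimate for differences then shows that the iteration is contractive on a shorter interval, in the norm
\[
\|\m\|_{L^\infty L^2}+\kappa\|u\|_{L^\infty L^2}+\|u\|_{L^2H^1}.
\]
The same estimate gives uniqueness. The existence time depends only on the compact set and on the $H^3$ norms of the data, which yields the continuation criterion.

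For $s\ge4$, the Moser product estimates make the commutators linear in the norms of highest order, with coefficients controlled by the estimates of order $s-1$. Hence smoothness in $x$ persists on the same interval. Smoothness in $t$ follows by differentiating the equations.

(ii) The linearized system for the variations $(v,\mathfrak n)$ consists of \eqref{lin}, with
\[
g=L_1(\mathfrak n,\nabla\mathfrak n)+\kappa L_2(v,\nabla v)+g^{(1)},
\]
and of the equation $\partial_t\mathfrak n+(u\cdot\nabla)\mathfrak n=L_3(\mathfrak n,v,\nabla v)+g^{(2)}$. Here the $L_j$ are linear expressions with smooth coefficients, and $g^{(1)},g^{(2)}$ are the sources. Estimates \eqref{a1}, \eqref{a2} and the linear transport estimate apply for every $s$, with constants determined by $(u,\m)$ on $[0,T]$. The same iteration therefore gives a smooth solution on successive intervals of fixed length, and hence on $[0,T]$.
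\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} A. Bernou, M. Duerinckx, A. Gloria, Homogenization of active suspensions and reduction of effective viscosity. arXiv:2301.00166.

\bibitem{Bo} M.E. Bogovski\u{\i}, Solution of the first boundary value problem for an equation of continuity of an incompressible medium. Dokl. Akad. Nauk SSSR {\bf 248} (1979), 1037--1040.

\bibitem{CNM} N.V. Chemetov, \v S. Ne\v casov\'a, B. Muha, Weak-strong uniqueness for fluid-rigid body interaction problem with slip boundary condition. J. Math. Phys. {\bf 60} (2019), 011505.

\bibitem{DE} B. Desjardins, M.J. Esteban, On weak solutions for fluid-rigid structure interaction: compressible and incompressible models. Comm. Partial Differential Equations {\bf 25} (2000), 1399--1413.

\bibitem{Du} M. Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models. arXiv preprint, 2023.

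\bibitem{DG} M. Duerinckx, A. Gloria, Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions. Arch. Rational Mech. Anal. {\bf 239} (2021), 1025--1060.

\bibitem{EM} W. E, P. Ming, Cauchy-Born rule and the stability of crystalline solids: dynamic problems. Acta Math. Appl. Sin. Engl. Ser. {\bf 23} (2007), 529--550.

\bibitem{Fe} E. Feireisl, On the motion of rigid bodies in a viscous incompressible fluid. J. Evol. Equ. {\bf 3} (2003), 419--441.

\bibitem{FRZ} E. Feireisl, A. Roy, A. Zarnescu, On the motion of a large number of small rigid bodies in a viscous incompressible fluid. J. Math. Pures Appl. {\bf 175} (2023), 216--236.

\bibitem{Ga} G.P. Galdi, An Introduction to the Mathematical Theory of the Navier-Stokes Equations. Steady-State Problems, Second Edition. Springer, New York, 2011.

\bibitem{GH} D. G\'erard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula. Arch. Rational Mech. Anal. {\bf 238} (2020), 1349--1411.

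\bibitem{GS} O. Glass, F. Sueur, Uniqueness results for weak solutions of two-dimensional fluid-solid systems. Arch. Rational Mech. Anal. {\bf 218} (2015), 907--944.

\bibitem{Ho} R.M. H\"ofer, Sedimentation of inertialess particles in Stokes flows. Comm. Math. Phys. {\bf 360} (2018), 55--101.

\bibitem{HMS} R.M. H\"ofer, A. Mecherbet, R. Schubert, Non-existence of mean-field models for particle orientations in suspensions. J. Nonlinear Sci. {\bf 34} (2024).

\bibitem{HS} R.M. H\"ofer, R. Schubert, The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 38} (2021), 1897--1927.

\bibitem{JO} P.-E. Jabin, F. Otto, Identification of the dilute regime in particle sedimentation. Comm. Math. Phys. {\bf 250} (2004), 415--432.

\bibitem{KMW} M. Kohr, S.E. Mikhailov, W.L. Wendland, Non-homogeneous Dirichlet-transmission problems for the anisotropic Stokes and Navier-Stokes systems in Lipschitz domains with transversal interfaces. arXiv:2104.07124.

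\bibitem{LM} A. Lefebvre-Lepot, B. Maury, Micro-macro modelling of an array of spheres interacting through lubrication forces. Adv. Math. Sci. Appl. {\bf 21} (2011), 535--557.

\bibitem{LS} T. L\'evy, E. Sanchez-Palencia, Suspension of solid particles in a Newtonian fluid. J. Non-Newtonian Fluid Mech. {\bf 13} (1983), 63--78.

\bibitem{MPP} D.W. McLaughlin, G.C. Papanicolaou, O.R. Pironneau, Convection of microstructure and related problems. SIAM J. Appl. Math. {\bf 45} (1985), 780--797.

\bibitem{Me} A. Mecherbet, Sedimentation of particles in Stokes flow. Kinet. Relat. Models {\bf 12} (2019), 995--1044.

\bibitem{NK} K.C. Nunan, J.B. Keller, Effective viscosity of a periodic suspension. J. Fluid Mech. {\bf 142} (1984), 269--287.

\bibitem{SST} J.A. San Mart\'{\i}n, V. Starovoitov, M. Tucsnak, Global weak solutions for the two-dimensional motion of several rigid bodies in an incompressible viscous fluid. Arch. Rational Mech. Anal. {\bf 161} (2002), 113--147.

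\bibitem{St} G. Strang, Accurate partial difference methods II. Non-linear problems. Numer. Math. {\bf 6} (1964), 37--46.

\end{thebibliography}
\end{document}
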